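# Enriques manifolds of index seven, and the indices for all known hyperkähler types

Claude

*Autonomous unpublished manuscript*

**Abstract.** Oguiso and Schröer asked which cyclic groups act freely on a compact hyperkähler manifold. The only known orders were 2, 3 and 4. We construct free actions of order 7, starting in dimension 12. We prove that for the known deformation types the possible orders are exactly 2, 3, 4 and 7. We also construct a free involution on an OG6 manifold and a free action of order 4 on a manifold of $K3^{[3]}$ type.

## 1. Introduction

An *Enriques manifold* is a quotient $X/G$ of an irreducible holomorphic symplectic manifold $X$ by a nontrivial group acting freely [OS, BNS]. Let $\dim X=2n$. Then $X$ is projective, and $G$ is cyclic and acts faithfully on $H^{2,0}(X)$. The *index* $d=|G|$ satisfies $d\mid n+1$ and $\varphi(d)<b_2(X)$ [OS, §2]. Oguiso and Schröer asked which indices occur.

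The best previous results were as follows; see [FRTV] for an account from 2026.

* There are examples of index 2 covered by $K3^{[n]}$ type, and of index 2, 3, 4 covered by generalized Kummer type $\mathrm{Kum}_n$ [OS, BNS]. No other index was known.
* The general bounds allow indices up to 66 for $K3^{[n]}$ type and up to 18 for $\mathrm{Kum}_n$ type; see [OS, PS].
* OG10 type covers no Enriques manifold [BGGG]. The case of OG6 was open.

**Theorem.** Let $n,d\ge2$.

**(a)** $\mathbb Z/d$ acts freely on some manifold of $\mathrm{Kum}_n$ type if and only if $d\mid n+1$ and either $d\in\{2,3,4\}$, or $d=7$ and $-7$ is a square modulo $4(n+1)$.

**(b)** $\mathbb Z/d$ acts freely on some manifold of $K3^{[n]}$ type if and only if $d=2$ and $n$ is odd, or $d=4$ and $n=3$.

**(c)** Some manifold of OG6 type has a free involution.

Thus index 7 occurs in dimension $14m-2$ whenever every prime factor of $m$ is $1$, $2$ or $4$ modulo 7. Since $d\mid 4$ for OG6, the theorem and [BGGG] give:

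**Corollary.** The indices of Enriques manifolds covered by the known deformation types are exactly $2,3,4,7$. OG10 is the only known type that covers no Enriques manifold.

Everything in the theorem is new except the examples of [OS, BNS]. We do not decide whether index 4 also occurs for OG6.

**Method.** Reede [Re], building on Beauville [Be2], studies the twisted involution $\iota^*(-)\otimes\mathcal L$ on the K3 cover of an Enriques surface, where $\mathcal L\otimes\iota^*\mathcal L$ is trivial. We use the same device for an automorphism $g$ of order $p$ and a *topological* line bundle $\mathcal L$. The $p$-th power of $g^*(-)\otimes\mathcal L$ is tensoring with the norm of $\mathcal L$. If the norm is trivial, but not equivariantly so, then $g$ has no fixed point. We compute how this obstruction varies under translations, using the commutator pairing of theta groups (studied for hyperkähler manifolds in [OG2]). The construction of index 7 is complete at the end of §4.

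## 2. Standard results

Put $\Lambda=H^2(X,\mathbb Z)$ and $N=n+1$. Root lattices are negative definite, and $U$ is the hyperbolic plane. We use the lattice theory of [Ni] freely. In (F2)–(F4), $X$ has $K3^{[n]}$ or $\mathrm{Kum}_n$ type.

**(F1)** The period map is surjective (Huybrechts). Manifolds related by a parallel transport Hodge isometry are bimeromorphic. If the isometry sends a Kähler class to a Kähler class, it is induced by an isomorphism (Verbitsky, Markman). See [Ma1].

**(F2)** There is a canonical realization $\Lambda=v^\perp\subset\widetilde\Lambda$, compatible with parallel transport, with $\widetilde\Lambda$ even unimodular and $v$ primitive.

* For $K3^{[n]}$ type, $\widetilde\Lambda$ has signature $(4,20)$ and $v^2=2n-2$. Parallel transport operators are the orientation-preserving isometries that extend to $\widetilde\Lambda$ [Ma1, §9].
* For $\mathrm{Kum}_n$ type, $\widetilde\Lambda=U^4$ and $v^2=2N$. Monodromy operators are the orientation-preserving isometries $\rho$ that extend with $v\mapsto\det(\rho)v$ [Ma2, Mo, Wi].

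**(F3)** A *wall* is a hyperplane $a^\perp\subset H^{1,1}(X,\mathbb R)$, where $a\in\widetilde\Lambda$ is orthogonal to $H^{2,0}$ and
$$(a,v)^2>a^2v^2,\qquad 0\le(a,v)\le v^2/2,$$
with $a^2\ge-2$ for $K3^{[n]}$ type and $a^2\ge0$ for $\mathrm{Kum}_n$ type. The walls cut the positive cone into chambers, one of which is the Kähler cone. Each chamber is carried to the Kähler cone of a birational model by a parallel transport Hodge isometry [BM, Yo; see KLM, §2].

**(F4)** For $K3^{[n]}$ type, birational automorphisms act faithfully on $\Lambda$. For $\mathrm{Kum}_n$ type, the automorphisms acting trivially on $\Lambda$ form a group $\mathrm{Aut}_0=\Gamma\rtimes\langle\tau\rangle$. Here $\Gamma\cong(\mathbb Z/N)^4$, and $\tau$ is an involution inverting $\Gamma$. This group deforms with $X$, so $X$ is $\Gamma$-equivariantly diffeomorphic to a generalized Kummer variety $K_n(A)$, with $\Gamma=A[N]$ acting by translations [Be1, BNS, HT].

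**(F5)** For a finite cyclic group acting on a smooth projective variety, the existence of a fixed point is an equivariant birational invariant [RY, Appendix].

We also use two elementary remarks.

* The invariant lattice of an isometry of prime order $p$ of a unimodular lattice is $p$-elementary. If the discriminant group of a lattice is killed by $k$, then those of the eigenlattices of an involution are killed by $2k$.
* Suppose $\langle g\rangle$ acts freely and every eigenvalue $\ne1$ of $g$ on $\Lambda$ has order $d$. Then a very general small equivariant deformation is still free and has $\mathrm{NS}=\Lambda^g$.

## 3. The norm obstruction

Let a finite group act smoothly on a compact simply connected manifold $X$, and fix an invariant metric. Give each complex line bundle a unitary connection with harmonic curvature. A *lift* of a group element $g$ to $\mathcal L$ is a parallel unitary bundle automorphism covering $g$. Since $\pi_1(X)=1$, a lift exists whenever $g$ fixes $c_1(\mathcal L)$, and it is unique up to a constant.

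Suppose $g^p=1$ and $\sum_{j=0}^{p-1}g^{j*}c_1(\mathcal L)=0$. The bundle
$$\mathrm{Nm}_g\mathcal L=\bigotimes_{j=0}^{p-1}g^{j*}\mathcal L$$
is flat, so it has a nonzero parallel section. Every lift $\psi$ to this bundle multiplies that section by a constant $\lambda(\psi)$, and $\lambda$ is multiplicative. Cyclic permutation of the factors gives a canonical lift $\hat g$ of $g$. Put $\nu(g)=\lambda(\hat g)$.

**Lemma 1.** If $g$ has a fixed point, then $\nu(g)=1$.

*Proof.* At a fixed point $x$, the map $\hat g$ permutes the factors of the line $\mathcal L_x^{\otimes p}$. It is therefore the identity there. ∎

Let $\Gamma$ be a normal abelian subgroup acting trivially on $H^2(X,\mathbb Z)$. Write it additively, and write $g\cdot a$ for conjugation. For lifts $\phi_a,\phi_b$ of $a,b\in\Gamma$ to any line bundle $\mathcal L$, put
$$e_{\mathcal L}(a,b)=\phi_a\phi_b\phi_a^{-1}\phi_b^{-1}\in\mathbb C^*.$$
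This is an alternating pairing. It is multiplicative in $\mathcal L$, and $e_{g^*\mathcal L}(a,b)=e_{\mathcal L}(g\cdot a,g\cdot b)$.

**Lemma 2.** Let $g$ and $\mathcal L$ be as in the definition of $\nu$. For $\gamma\in\Gamma$ put $a_j=\sum_{i<j}g^i\cdot\gamma$, and suppose $a_p=0$. Then $g_\pm=(\pm\gamma)\circ g$ satisfy $g_\pm^p=1$, and
$$\nu(g_+)\,\nu(g_-)=\nu(g)^2\prod_{j=0}^{p-1}e_{\mathcal L}(a_j,a_{j+1})^{-1}.$$

*Proof.* We have $g_\pm^j=(\pm a_j)\circ g^j$. Choose lifts $\phi_j$ of $a_j$ with $\phi_0=\phi_p=\mathrm{id}$. They give parallel isomorphisms
$$\Phi_\pm=\bigotimes_j\phi_j^{\pm1}\colon\mathrm{Nm}_g\mathcal L\to\mathrm{Nm}_{g_\pm}\mathcal L.$$
Following the factor $\mathcal L_{g^{j+1}x}$ shows that $\Phi_\pm^{-1}\hat g_\pm\Phi_\pm=\psi_\pm\hat g$, where
$$\psi_+=\bigotimes_j g^{j*}(\phi_j^{-1}\phi_{j+1}),\qquad \psi_-=\bigotimes_j g^{j*}(\phi_j\phi_{j+1}^{-1})$$
are lifts of $\pm\gamma$ to $\mathrm{Nm}_g\mathcal L$. Hence $\nu(g_\pm)=\lambda(\psi_\pm)\nu(g)$. Finally, $\psi_+\psi_-$ is the scalar
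$$\prod_j\phi_j^{-1}\phi_{j+1}\phi_j\phi_{j+1}^{-1}=\prod_j e_{\mathcal L}(-a_j,a_{j+1}).\qquad∎$$

**Lemma 3.** If $X$ has $\mathrm{Kum}_n$ type, every alternating pairing on $\Gamma\cong(\mathbb Z/N)^4$ equals $e_{\mathcal L}$ for some topological line bundle $\mathcal L$.

*Proof.* The pairing can be computed from any continuous unitary lifts whose commutator is constant. Indeed, such lifts differ from parallel ones by functions $e^{2\pi if_a}$ and $e^{2\pi if_b}$. This changes the commutator by $e^{2\pi iF}$, where $F$ is a sum of differences of translates of $f_a$ and of $f_b$. The function $F$ is constant and has $\Gamma$-average zero, so $F=0$. By (F4) we may therefore take $X=K_n(A)$, with $A=V/\Pi$.

Let $E$ be an integral alternating form on $\Pi$. Let $\mathcal M$ be a unitary line bundle on $A$ with translation-invariant curvature of class $E$. Let $W\subset A^N$ be the kernel of the sum map $\Sigma$.

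For $a\in A[N]$, the bundle $P=t_a^*\mathcal M\otimes\mathcal M^{-1}$ is flat, and the flat bundle $P^{\boxtimes N}\cong\Sigma^*P$ is trivial on $W$. So diagonal translation by $a$ has a parallel lift $\phi_a$ to $\mathcal M^{\boxtimes N}|_W$. It commutes with $\mathfrak S_N$, as one checks at the origin. Stabilizers in $\mathfrak S_N$ act trivially on fibres. Hence the bundle and the $\phi_a$ descend to $W/\mathfrak S_N$, and they pull back to $X$.

Represent $a,b$ by $\tilde a,\tilde b\in\frac1N\Pi$. The commutator is the holonomy around the parallelogram in $W$ spanned by $(\tilde a,\dots,\tilde a,(1-N)\tilde a)$ and the analogous vector for $b$. It equals
$$\exp\big(\pm2\pi iN(N-1)E(\tilde a,\tilde b)\big)=\exp\big(\mp2\pi iNE(\tilde a,\tilde b)\big).$$
As $E$ varies, this gives every alternating pairing on $A[N]$. ∎

## 4. Index seven

Assume $N=7m$ and $4Nc-b^2=7$ for some integers $b,c$. Then $7\mid b$ and $7\nmid m$.

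**Step 1: the manifold.** Let $\zeta=e^{2\pi i/7}$. Give $T=\mathbb Z[\zeta]$ the form $\mathrm{Tr}(\alpha x\bar y)$, where $\alpha=(\zeta+\bar\zeta)(2-\zeta-\bar\zeta)/7$. Explicitly,
$$(\zeta^i,\zeta^j)=-2,\ 2,\ -1,\ 0\quad\text{for}\quad i-j\equiv0,\ \pm1,\ \pm2,\ \pm3\pmod 7.$$
So $T$ is even. Its determinant is $7^5\,\mathrm{Norm}(\alpha)=7$. Exactly one of the three real conjugates of $\alpha$ is positive, so $T$ has signature $(2,4)$. Multiplication by $\zeta$ is an isometry $\rho$ of order 7, necessarily trivial on $T^\vee/T\cong\mathbb Z/7$.

Let $P$ have Gram matrix $\begin{pmatrix}2N&b\\b&2c\end{pmatrix}$, with first basis vector $v$. By Milgram's formula, $P$ and $T$ have opposite discriminant forms. They therefore glue to $U^4$, and $\rho$ extends by the identity on $P$.

Since $(v,P)=7\mathbb Z$, a generator $h$ of $v^\perp\cap P$ has $h^2=2m$. Comparing determinants gives
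$$\Lambda:=v^\perp=T\oplus\mathbb Zh.$$

By (F1), there is a manifold $X$ of $\mathrm{Kum}_n$ type whose period is a positive eigenline of $\rho$ in $T\otimes\mathbb C$. As $T\otimes\mathbb Q$ is irreducible, $\mathrm{NS}(X)=\mathbb Zh$. By Huybrechts' projectivity criterion, $h$ or $-h$ is ample. The isometry $\rho$ has odd order and acts trivially on $\Lambda^\vee/\Lambda$, so it is a monodromy operator. Hence it is induced by an automorphism.

**Step 2: a lift of order seven.** Let $\mathcal G\subset\mathrm{Aut}(X)$ be the preimage of $\langle\rho\rangle$. Write $\Gamma=\Gamma_7\oplus\Gamma'$ with $\Gamma_7\cong\mathbb F_7^4$. The group $K=\Gamma'\rtimes\langle\tau\rangle$ has order prime to 7.

The conjugates of $K$ in $\mathcal G$ are the groups $\Gamma'\rtimes\langle a\tau\rangle$ with $a\in\Gamma_7$, and $\Gamma_7$ permutes them simply transitively. So the normalizer of $K$ has order $7|K|$ and meets $\mathrm{Aut}_0$ in $K$. It contains an element $g$ of order 7, which acts on $\Lambda$ as a generator of $\langle\rho\rangle$.

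**Step 3: the action on $\Gamma_7$.** Write $e_{\mathcal L}=\zeta^{B_{\mathcal L}}$ on $\Gamma_7$. By Lemma 3, the equivariant map
$$B\colon\Lambda/7\Lambda\to(\wedge^2\Gamma_7)^*$$
is surjective, so its kernel has dimension 1. The submodule $T/7T$ is a single Jordan block of size 6. Hence $(g-1)^4\ne0$ on $\wedge^2\Gamma_7$.

If $\Gamma_7$ were decomposable, $\wedge^2\Gamma_7$ would be a sum of submodules of dimension at most 4, and $(g-1)^4$ would vanish. Thus $\Gamma_7$ is a single Jordan block, with basis $\gamma_k=(g-1)^{k-1}\cdot\gamma$ for $1\le k\le4$.

Since $h$ is invariant,
$$B_h(\gamma_3,\gamma_4)=B_h(g\cdot\gamma_2,g\cdot\gamma_4)-B_h(\gamma_2,\gamma_4)=0.$$
By surjectivity of $B$, there is therefore a line bundle $\mathcal L$ with $c_1(\mathcal L)\in T$ and $B_{\mathcal L}(\gamma_3,\gamma_4)\ne0$. Its class satisfies $\sum_j g^{j*}c_1(\mathcal L)=0$.

**Step 4: the obstruction.** In Lemma 2 we have $a_j=\sum_{k=1}^4\binom jk\gamma_k$. So $a_7=0$, and
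$$\sum_{j=0}^6B_{\mathcal L}(a_j,a_{j+1})=\sum_{k\ne l}c_{kl}\,B_{\mathcal L}(\gamma_k,\gamma_l),\qquad c_{kl}=\sum_{j=0}^6\binom jk\binom j{l-1}.$$
A polynomial of degree less than 6 sums to zero over $\mathbb F_7$. Hence the only coefficients that survive are
$$c_{34}=517\equiv-1,\qquad c_{43}=281\equiv1\pmod 7.$$
The sum equals $-2B_{\mathcal L}(\gamma_3,\gamma_4)\ne0$.

By Lemma 2, the numbers $\nu(g),\nu(g_+),\nu(g_-)$ are not all 1. By Lemma 1, one of $g,g_+,g_-$ has no fixed point. It has prime order 7, so it generates a free action. ∎

## 5. The other examples

### 5.1. The known ones [OS, BNS]

An Enriques involution of a K3 surface $S$ acts freely on $S^{[n]}$ for odd $n$.

Let $d\in\{2,3,4\}$ divide $N$. On a product $A=E\times F$ of elliptic curves, take $f(x,y)=(\zeta_dx,\,y+y_0)$ with $y_0$ of order $d$. Choose $0\ne e\in E$ with $\zeta_de=e$. Then $f$ preserves the fibre of $A^{[N]}\to A$ over $(e,0)$. A cycle invariant under a nontrivial power of $f$ has sum in $0\times F$, so the action on this fibre is free.

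### 5.2. OG6

Take $A,f,e$ as above with $d=2$ and $E,F$ non-isogenous. Then $f$ acts trivially on $\mathrm{NS}(A)$. So it acts on the moduli space $M$ of semistable sheaves with Mukai vector $(2,0,-2)$, for a generic polarization.

The fibres of
$$M\to A\times\hat A,\qquad\mathcal F\mapsto(\Sigma c_2(\mathcal F),\det\mathcal F)$$
are all isomorphic. The blow-up of a fibre along its reduced singular locus is a manifold of OG6 type [OG1, PR]. As $\deg c_2=2$, the fibre $K$ over $((e,0),\mathcal O_A)$ is preserved by $f$.

Suppose a polystable sheaf $\mathcal F\in K$ is fixed. We claim it is pulled back from $A/f$.

* If $\mathcal F$ is stable, it is simple and invariant, so it descends.
* Otherwise $\mathcal F=(I_p\otimes P)\oplus(I_q\otimes P')$ with $P,P'\in\hat A$. Since $f(p)\ne p$, the involution exchanges the summands, and again $\mathcal F$ descends.

Thus $c_2(\mathcal F)\in\mathrm{CH}_0(A)$ is a combination of cycles $[x]+[f(x)]$. Its sum lies in $0\times F$, a contradiction. So $f$ acts freely on $K$, and hence on its blow-up. This proves (c). ∎

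### 5.3. Index four for $K3^{[3]}$ type

Let $W=U^2\oplus E_8$. For a primitive isotropic $f\in W$, put
$$L(f)=(W+\mathbb Z\tfrac f2)(2)\cong U\oplus U(2)\oplus E_8(2).$$
Its discriminant form is the subquotient $f^\perp/f$ of $W/2W$, with $q(x)=x^2/2 \bmod 2$. An isometry of $W$ fixing $f$ modulo 2 preserves $L(f)$.

Call an involution $\theta$ of this quadratic space *special* if $\theta-1$ has rank 4 and $(x,\theta x)=0$ for all $x$. Then $I=\mathrm{im}(\theta-1)$ is totally singular, and $\theta$ is determined by $I$ and a nondegenerate alternating form on $I^*$. By Witt's theorem, all special involutions are conjugate. We construct two.

*The first.* Let $\theta$ swap the two copies of $U$ and act as $(1,-1)$ on $D_4^+\oplus D_4^-\subset E_8$. Both eigenlattices are isometric to $U(2)\oplus D_4$. The number $(x,\theta x)$ is always even, and $\theta-1$ has rank 4 modulo 2.

Choose $u\in U$ with $u^2=2$. Choose roots $\beta_+\in D_4^+$ and $\alpha,\beta_-\in D_4^-$ with $(\alpha,\beta_-)=1$. Put
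$$v=(u,-u,\alpha),\qquad f=(u,u,\beta_++\beta_-).$$
In $W$ we have $v^2=2$, $f^2=0$, $(v,f)=1$, $\theta v=-v$ and $\theta f\equiv f \bmod 2$. Since $f^\perp/f\cong\langle v,f\rangle^\perp$ modulo 2, the involution $\theta$ is special on $f^\perp/f$.

*The second.* Let $J$ be an isometry of $W$ with $J^2=-1$. We take it to act on $U^2=(M_2(\mathbb Z),2\det)$ by left multiplication by a quarter turn, and on $E_8$ by its Gaussian structure. For a matrix unit $x\in U^2$, the vector $f'=x+Jx$ is primitive, isotropic and fixed modulo 2.

On $W/2W$, the kernel of $1+J$ has dimension 6 and lies in $f'^\perp$. So $(1+J)f'^\perp$ has dimension 5, and it contains $f'$ because $(x,f')=0$. As $(y,Jy)=0$ for all $y$, the isometry $J$ is special on $f'^\perp/f'$.

*Gluing.* We can therefore glue $L(f)$ and $L(f')$ to an even unimodular lattice $\widetilde\Lambda$ of signature $(4,20)$, carrying the isometry $\rho=\theta\oplus J$. The plane $\langle v,f/2\rangle\cong U$ splits off, leaving the K3 lattice.

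A very general positive vector in the $i$-eigenspace of $J$ is the period of a K3 surface $S$ with $\mathrm{NS}(S)=U(2)\oplus E_8(2)$. This surface has an Enriques involution $\iota$, which induces $\rho^2$. Identify $\widetilde\Lambda$ with the Mukai lattice of $S$ so that $v=(1,0,-2)$. The isometry $\rho$ rotates the period plane and fixes positive $(1,1)$-classes. By (F2), it is a Hodge monodromy operator of $S^{[3]}$.

*No wall contains $\Lambda^\rho$.* Suppose a wall $a^\perp$ does. Then $a\in L(f)$ and $\theta a=-a$. If $a\in f/2+W$, then $(u,u,\beta_+)\in(1+\theta)W$, so $\beta_+$ pairs evenly with $D_4^+$, which is false.

Hence $a$ lies in the eigenlattice $U(2)\oplus D_4$ of $W$. In the form of $W$, the inequalities of (F3) force $a^2=0$ and $(a,v)=1$. But a vector of $U(2)\oplus D_4$ with square divisible by 4 pairs evenly with the whole lattice. This is a contradiction.

By (F1), (F3) and (F4), $\rho$ is induced by an automorphism $g$ of order 4 of a birational model of $S^{[3]}$. Its square acts as $1$ on $\mathrm{NS}$ and as $-1$ on the transcendental lattice. By (F4), $g^2$ is the birational transform of $\iota^{[3]}$. By (F5), $g^2$ has no fixed point, so $\langle g\rangle$ acts freely. ∎

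## 6. A trace formula

From now on $\langle g\rangle$ has order $d$ and acts freely on $X$, of $K3^{[n]}$ or $\mathrm{Kum}_n$ type. Let $h$ be an invariant ample class. Extend $g$ to $\widetilde\Lambda$ with $gv=\pm v$, taking $gv=v$ if $d$ is odd.

**Lemma 4.** There is a character $\epsilon\colon\langle g\rangle\to\{\pm1\}$ such that every nontrivial element satisfies
$$t+\epsilon\,(1+z+\bar z)=s\,(1+\bar z),\tag{1}$$
where $z,t,s$ are its traces on $H^{0,2},H^{1,1},H^{1,2}$.

*Proof.* By [GS], $(h^{1,1},h^{1,2})$ is $(21,0)$ for $K3^{[n]}$ type and $(5,4)$ for $\mathrm{Kum}_n$ type. Moreover $h^{1,q}=h^{1,2}$ for even $q\in[2,2n-2]$, and $h^{1,q}=h^{1,1}+1$ for odd $q\in[3,2n-3]$.

Multiplication by the conjugate symplectic form $\bar\sigma$ satisfies hard Lefschetz [Fu]. Hence
$$H^{1,*}=\bigoplus_{j<n}\bar\sigma^jH^{1,1}\oplus\bigoplus_{j<n-1}\bar\sigma^jH^{1,2}\oplus\bigoplus_{j<n-2}\bar\sigma^j\ell,$$
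where, for $n\ge3$, $\ell\subset H^{1,3}$ is the primitive line.

We have $\ell\cong Q^{1,3}$, where $Q=H^4(X,\mathbb Q)/\mathrm{Sym}^2\Lambda_{\mathbb Q}$. The algebra $\mathfrak{so}(\Lambda_{\mathbb Q})$ acts naturally on $Q$ and determines its Hodge structure [LL]. Since $Q^{4,0}=0$ and $\dim Q^{3,1}=1$, the representation $Q$ is the standard one plus a trivial one. Thus $\mathrm{Hom}_{\mathfrak{so}}(\Lambda_{\mathbb Q},Q)$ is a rational line, on which the group acts by a sign $\epsilon$. The eigenvalue on $\ell$ is $\epsilon z$. For $n=2$ put $\epsilon=1$.

Write $[k]=1+z+\dots+z^{k-1}$. The holomorphic Lefschetz formula for $\Omega^1_X$ gives
$$-t[n]+s[n-1]-\epsilon z[n-2]=0.$$
Multiply by $z$ and use $[n+1]=0$. ∎

## 7. Kummer type: the remaining indices

Since $\varphi(d)\le6$ and subgroups also act freely, it suffices to treat $d=7$ and to exclude $d=5,6,8,9,14$. Every Galois conjugate of $s$ has absolute value at most 4.

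If $P\subset\widetilde\Lambda$ has rank 2 and contains $v$, completing $v$ to a basis shows that
$$-\det P\text{ is a square modulo }4N.\tag{2}$$

**The cases $d=7,9,14$.** The characteristic polynomial on $\Lambda$ is $(x-1)\Phi_d(x)$, so $gv=v$ by (F2). The lattice $P=\widetilde\Lambda^g$ is even and positive definite of rank 2, so $\det P\ge3$. With $T=P^\perp$, its discriminant group is a quotient of $T^\vee/(1-g)T^\vee$. Hence $\det P$ divides $\Phi_d(1)$, which is $7$, $3$, $1$ respectively.

This excludes $d=14$. By (2) it excludes $d=9$, since $-3$ is not a square modulo 9. For $d=7$, (2) is the condition in (a).

**The case $d=5$.** The trace on $\Lambda$ is 2 and $\epsilon=1$, so (1) reads $3=s(1+\bar z)$. Some conjugate of $1+\bar z$ has absolute value $2\cos(2\pi/5)<3/4$, a contradiction.

**Preliminaries for $d=6,8$.** For $d=8$, the lattice $L=\widetilde\Lambda^{g^4}$ is 2-elementary of signature $(2,2)$, and $\det(g|_L)=1$. On the negative plane $\{h,v\}^\perp\subset L_{\mathbb R}$, the map $g$ is a rotation if $gv=v$ and a reflection if $gv=-v$.

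For $d=6$, put $L_2=\widetilde\Lambda^{g^3}$ and $L_3=\widetilde\Lambda^{g^2}$. These are 2-elementary and 3-elementary respectively. Formula (1) for $g^2$ gives $t\ne5$, so $L_3$ has rank 2 or 4. Formula (1) for $g^3$ gives $t=\pm1$. By the determinant condition in (F2), $L_2$ has signature $(2,2)$ if $gv=v$, and $(1,1)$ if $gv=-v$. In the latter case $g^2$ is trivial on $L_2$, so $L_3\supset L_2+\mathbb Zv$ has rank 4.

**The cases $d=6,8$ with $gv=-v$.** The lattice $R=\ker(g+1)$ has signature $(1,1)$. It is an eigenlattice of an involution of $L_3$ or of $L$. So its discriminant group is killed by 6 if $d=6$, and by 4 if $d=8$.

Choose a basis $v,a$ of $R$ with $0\le(a,v)\le N$. If $a^2\ge0$, then $h$ lies on the wall $a^\perp$, which is impossible. So $a^2<0$, and
$$|\det R|\ge2N|a^2|\ge4d.$$
For $d=8$ this contradicts $|\det R|\le16$. For $d=6$ it forces $|\det R|=36$. Then the form on $R$ is divisible by 6, so $|\det R|\ge12N\ge72$, a contradiction.

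**The case $d=8$ with $gv=v$.** Suppose $g|_L=1$. Then $t=3-z-\bar z$. Conjugate (1) so that $z+\bar z=-\sqrt2$. The left side is then at least 4, while the right side has absolute value less than 4.

Otherwise $P=L^g$ is positive definite of rank 2, and is an eigenlattice of an involution of $L$. So $\det P\in\{4,8,16\}$. Since $32\mid4N$, (2) excludes 4 and 8. In the last case $P=\langle4\rangle^2$, which has no primitive vector of square divisible by 16.

**The case $d=6$ with $gv=v$ and $g|_{L_2}\ne1$.** Put $P=L_2^g$. Its complement in $L_2$ is $Q\cong A_2(k)$, and $P\oplus Q$ has index a power of 3 in $L_2$. The 2-part of $Q^\vee/Q$ is 2-elementary, and $g$ acts trivially on the odd part. Hence $k\in\{1,2\}$, and $P$ and $Q$ are glued along $\mathbb Z/3$.

Since $3\mid v^2$, the vector $v/3$ generates the 3-part of $P^\vee/P$. So $L_2$ contains $a=v/3+l$ with $l\in Q^\vee$ and $l^2=-2k/3$. Then $a^2=(2N-6k)/9\ge0$ and $(a,v)=v^2/3$. Thus $h$ lies on a wall, a contradiction.

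**The case $d=6$ with $gv=v$ and $g|_{L_2}=1$.** Now $L_2=L_3$ is unimodular, hence isometric to $U^2$. Deform so that $\mathrm{NS}(X)=\Lambda^g$.

The vector $v$ lies in a hyperbolic plane of $L_2$. Let $\delta$ generate its complement in that plane. By Eichler's criterion and (F2), some parallel transport to a generalized Kummer variety sends $\pm\delta$ to half the exceptional class. By surjectivity of the period map for 2-tori [Sh] and (F1), $X$ is birational to some $K_n(A)$.

Since $g$ is trivial on $\mathrm{NS}$, it acts biregularly on $K_n(A)$ and preserves the exceptional divisor. The action is free by (F5). By [BNS], an automorphism preserving that divisor comes from an affine map $f=t_c\circ f_0$ of $A$ with $Nc=0$. Here $f$ has order 6.

Let $\alpha,\beta$ be the eigenvalues of $f_0$. Both $\alpha\beta$ and $\alpha\bar\beta$ have order 6. So $\{\alpha,\beta\}=\pm\{1,\zeta_6\}$ for a primitive sixth root of unity $\zeta_6$.

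* *Sign $+$.* As $1-\zeta_6$ is a unit, $F=\ker(1-f_0)$ is a connected elliptic curve. A union $Z$ of $N/6$ distinct free orbits has sum in $F$. A translate of $Z$ by a suitable point of $F$ has sum zero, and is a fixed point of $g$.
* *Sign $-$.* Here $f$ has a fixed point $x_0$, and $Nx_0$ lies in the one-dimensional group $C=\ker(1-f_0^2)$. Choose distinct $c_1,\dots,c_N\in C$ with sum $-Nx_0$. Then $\{x_0+c_i\}$ is a fixed point of $g^2$.

Both cases contradict freeness. This proves (a). ∎

## 8. $K3^{[n]}$ type: the remaining indices

Suppose $g$ has prime order $p$. Invariant line bundles descend to the quotient, so $p$ divides $\chi(x)=\binom{x^2/2+n+1}{n}$ for all $x\in\Lambda^g$. This function is $p$-adically continuous and equals 1 when $x^2=-2$. Hence
$$\Lambda^g\otimes\mathbb Z_p\text{ does not represent }-2.\tag{3}$$

### 8.1. No odd primes

Let $d=p$ be an odd prime. By (1), the trace of $g$ on $\widetilde\Lambda$ is zero. So $p\mid24$, that is, $p=3$, and $L=\widetilde\Lambda^g$ has signature $(2,6)$. Deform so that $\mathrm{NS}(X)=\Lambda^g$.

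Over $\mathbb Q$, the lattice $L^\perp$ is a sum of eight rescaled copies of $A_2$. So the 3-elementary lattice $L$ has square determinant. As $3\nmid v^2$, the form on the rank 7 lattice $\Lambda^g$ is therefore nonzero modulo 3. By (3), there is $x\in\Lambda^g$ with $x^2\equiv-1\pmod3$.

We claim that there is $a\in L$ such that
$$a^2=-2,\qquad(a,v)=n-1,\qquad\langle a,v\rangle\text{ is primitive}.\tag{4}$$
Over $\mathbb Z_3$, take $a=v/2+cx$ with $c^2x^2=-(n+3)/2$; this is solvable since $n\equiv2\pmod 3$. At any other prime, $L$ is even unimodular of rank 8. We may write $v=e_1+(n-1)f_1$ in a summand $U^2$ and take $a=e_1+e_2-f_2$. Strong approximation for this indefinite affine quadric in seven variables gives a global solution. It can be chosen primitive at the finitely many primes dividing $\det\langle a,v\rangle=-(n-1)(n+3)$.

By (F3), $a^\perp$ gives a facet of the Kähler cone of a birational model $X'$. Since $g$ is trivial on $\mathrm{NS}$, it acts biregularly on $X'$, and freely by (F5). It preserves the locus $Z$ covered by rational curves in the corresponding extremal ray.

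Primitive embeddings of $\langle a,v\rangle$ in $\widetilde\Lambda$ are unique up to isometry. By (F2), all extremal rays of type (4) are therefore related by parallel transport. (Replace $a$ by $v-a$ to adjust the sign. Reflect in a vector of square 2 in $\langle a,v\rangle^\perp$ to adjust the orientation.) Amerik and Verbitsky prove that, for $b_2>5$, extremal rays related by parallel transport have homeomorphic loci [AV, §1.4].

We compute this locus in one example, the standard Lagrangian plane. Let $\pi\colon S\to\bar S$ contract a $(-2)$-curve $C$ on a projective K3 surface, and let $\mathcal M$ be a line bundle of degree $n-1$ on $C$. Let $\xi\subset S$ have length at most $n+1$. Successive residual sequences along $C$ have quotients $\mathcal O_C(n-1+2k-l_k)$, where $l_k\le n+1$ is the length of the intersection of $C$ with the $k$-th residual scheme. So $R^1\pi_*(I_\xi\otimes\mathcal M)=0$, unless $\xi\subset C$ has length $n+1$. After twisting $\mathcal M$ by a sufficiently ample bundle from $\bar S$, the same holds for $H^1(I_\xi\otimes\mathcal M)$.

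Thus $\xi\mapsto H^0(I_\xi\otimes\mathcal M)$ defines a morphism from $S^{[n]}$ to a Grassmannian. Its only fibre with more than one point is $C^{[n]}\cong\mathbb P^n$. The contracted ray is orthogonal to $C^\perp\subset H^2(S)$ and to $c_1(\mathcal M)-\delta$, where $2\delta$ is the exceptional class. So it is proportional to $2C-\delta$. It has type (4), with $v=(1,0,1-n)$ and $a=(1,\pm C,0)$.

Hence $Z$ is homeomorphic to $\mathbb{CP}^n$. The Lefschetz number of $g$ on $Z$ is $n+1\ne0$, contradicting freeness.

### 8.2. Index four forces $n=3$

Let $d=4$, so $n\equiv3\pmod4$. Put $\iota=g^2$. By (1), $\Lambda^\iota$ has signature $(1,10)$, and the $(-1)$-eigenspace of $g$ in it is negative definite of rank 5 or 6. The lattice $L=\widetilde\Lambda^\iota$ is 2-elementary of signature $(2,10)$.

*Step 1: all squares in $\Lambda^\iota$ are divisible by 4.* Suppose $x^2\equiv2\pmod4$. Let $K=\{v,x\}^\perp\subset L$, of rank 10. The group $2(K^\vee/K)$ lies in the image of $L/K\cong\mathbb Z^2$. So the 2-adic Jordan components of $K$ of scales 1 and 2 have total rank at least 8. Hence $K\otimes\mathbb Z_2$ contains $U$ or $U(2)$, and represents $-2-x^2$. This contradicts (3).

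*Step 2: $W=(2L^\vee+\mathbb Zv)(\frac12)$ is even and unimodular.* Only the prime 2 matters, and $(v,L)$ is $\mathbb Z$ or $2\mathbb Z$.

* Suppose $(v,w)=1$ for some $w\in L$. Then $\langle v,w\rangle$ splits off over $\mathbb Z_2$. By Step 1, its complement is $M(2)$ with $M$ even unimodular. So $W\otimes\mathbb Z_2=\langle v,2w\rangle(\frac12)\oplus M$, as required.
* Suppose $(v,L)=2\mathbb Z$. Then $|\det\Lambda^\iota|=|\det L|(n-1)/2$, with $(n-1)/2$ odd. The left side is divisible by $2^{12}$, because $\Lambda^\iota(\frac12)$ is even of odd rank 11. So $W=L(\frac12)$ is unimodular. If $W$ were odd, $v$ would be characteristic, since its complement is even. That would give $n-1\equiv0\pmod8$, which is false.

*Step 3: the eigenlattice $R=\ker(g+1)\subset W$.* We have $2L^\vee=(1+\iota)\widetilde\Lambda$. For $x=(1+\iota)y$, we have $(x,gx)=4(y,gy)$ in $\widetilde\Lambda$. Also $(v,gv)=\pm v^2$ is divisible by 4. So the symmetric form $(x,gx')$ on $W$ is even and unimodular.

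Its signature, and that of $W$, are divisible by 8. Subtracting, the signature of $R$ is divisible by 4. Of the possibilities $(0,5),(0,6),(1,5),(1,6)$, only $(1,5)$ remains, and so $v\in R$.

The lattice $R$ is 2-elementary, and all vectors of $R^\vee=\frac{1-g}2W$ have integral square. By Nikulin's classification, $R\cong U(k)\oplus D_4$ with $k\in\{1,2\}$.

*Step 4: a wall.* We use the form of $R$, in which $v^2=n-1$. Write $v=\alpha e+\beta f+y$, where $e,f$ are isotropic, $(e,f)=k$, $y\in D_4$ and $\alpha,\beta>0$. Among all such splittings, take $\beta$ minimal.

Transvections along $e$ change $y$ by $\beta x$, where $x\in D_4$ if $k=1$, and $x\in2D_4^\vee\cong D_4(2)$ if $k=2$. These lattices have squared covering radius $k$. So we may assume $|y^2|\le k\beta^2$. Minimality gives $\alpha\ge\beta$, hence $v^2\ge k\beta^2$ and
$$(v,e)^2=k^2\beta^2\le2v^2.$$
If $n\ge7$, then $v^2=6$ or $v^2\ge10$, and in either case $0<(v,e)\le v^2/2$. Then $h$ lies on the wall $e^\perp$, a contradiction. So $n=3$.

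Since $d\mid n+1$, this also excludes every $d$ divisible by 8. Part (b) follows, and the theorem is proved. ∎
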